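\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ch}{ch}
\newcommand{\II}{\mathrm{II}}
\newcommand{\III}{\mathrm{III}}

\title{HIGGS BUNDLES AND LINES ON SMOOTH SURFACES IN PROJECTIVE THREE-SPACE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\subset\mathbb P^3$ be a smooth complex surface of degree $d\ge 5$. We prove that $X$ contains at most $d(477d-888)/58<8.23\,d^2$ lines. The bounds of Clebsch, Segre and Bauer--Rams all have leading term $11d^2$. The proof combines the Bogomolov inequality for a Higgs bundle of rank six with an estimate of the average number of lines of $X$ which meet a given one.
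\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\mathbb P^3$ be a smooth complex surface of degree $d\ge 3$ and let $\ell$ be the number of its lines. One has $\ell=27$ for $d=3$, and the maximum for $d=4$ is $64$ \cite{Segre43,R-S15}. To find the maximum in higher degree is a classical open problem.

The flecnodal divisor of Salmon and Clebsch gives $\ell\le d(11d-24)$. Segre \cite{Segre43} lowered this to $(d-2)(11d-6)$, and \cite{B-R19} proves $\ell\le 11d^2-30d+18$, the best published bound for $d\ge 6$. For quintics, \cite{R-S18} gives $\ell\le 127$. On the other side, the Fermat surface has $3d^2$ lines, and better examples exist in some special degrees \cite{B-S07,Y-Z26}. Under additional hypotheses on the lines, \cite{B-S07} obtains the bound $d(7d-12)$, a value which is attained for $d=4,6,8,12$.

A different way to count rational curves is to use orbifold Bogomolov--Miyaoka--Yau inequalities \cite{Langer03,Miyaoka08}. This works for lines on complete intersections of higher codimension, but gives no bound in $\mathbb P^3$ \cite{Miyaoka09}. We use an inequality of the same kind for a larger bundle. It involves the number of pairs of incident lines, which we therefore have to control first.

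Let $v(L)$ be the number of other lines of $X$ meeting a line $L\subset X$. Through a general point of $L$ there is a second asymptotic line. We write its order of contact with $X$ as $m+3$ and call $m=m(L)\ge 0$ the \emph{index} of $L$. The lines of index zero are Segre's lines of the first kind, for which $v(L)\le 8d-14$ \cite{Segre43}. This bound fails for other lines, already on quartics \cite{R-S15}. We shall use the following substitute.

\begin{thm}\label{valency}
One can attach to each line $L\subset X$, of index $m$, integers $a(L),b(L)\ge 0$ in such a way that $\sum_La(L)=\sum_Lb(L)$ and
$$
v(L)\le 8d-14+\frac{m(m-1)}{m+1}(d-2)+a(L)-b(L).
$$
Moreover $(m+1)a(L)\le 2d-4$, $b(L)\le 2d-4$, and $a(L)=0$ if $m$ is even.
\end{thm}

Thus Segre's bound remains true on average as long as all indices are at most one. The proof compares $X$ with the ruled surface swept out by the second asymptotic lines, whose Taylor expansion is given by Lagrange's formula.

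Our main result requires no hypothesis on the lines.

\begin{thm}\label{main}
A smooth complex surface $X\subset\mathbb P^3$ of degree $d\ge 5$ contains at most
$$
\frac{d(477d-888)}{58}
$$
lines. If all its lines have index at most one, it contains at most $\frac58d(13d-24)$ lines.
\end{thm}

Here are some values of the first bound:
$$
\begin{array}{|c||c|c|c|c|c|c|}
\hline
d & 6 & 7 & 8 & 10 & 12 & 20\\
\hline\hline
\text{\cite{B-R19}} & 234 & 347 & 482 & 818 & 1242 & 3818\\
\hline
\text{Theorem \ref{main}} & 204 & 295 & 403 & 669 & 1000 & 2983\\
\hline
\end{array}
$$

Simpson \cite{Simpson88} derived the Miyaoka--Yau inequality from the stability of the Higgs bundle $\mathcal O_X\oplus T_X$. We take its symmetric square and modify only the last summand, along the lines, with weights adapted to the numbers $v(L)$.

We should stress that the problem of the maximum remains open. Theorem \ref{main} falls short of $d(7d-12)$, and we do not expect it to be sharp.

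\section{Background Material and Preliminaries}

We write $H$ for the hyperplane class, $T=T_X$ and $K=K_X=(d-4)H$. Recall that $3c_2(X)-K^2=2d(d-1)^2$, and that $L^2=2-d$ for every line $L\subset X$.

\subsection{The Flecnodal Divisor}

Write $X$ locally as a graph $z=f(x,y)$ in affine coordinates. The quadratic terms of the Taylor expansions of $f$ define the second fundamental form $\II\in H^0(X,S^2T^*\otimes\mathcal O_X(d))$. It vanishes at finitely many points only, since the Gauss map of $X$ is finite. The cubic terms give local sections $\III$ of $S^3T^*\otimes\mathcal O_X(d)$, which are well defined modulo $\II\cdot T^*$. Hence the resultant of $\II$ and $\III$ is a global section of
$$
\mathcal O_X(5dH+6K)=\mathcal O_X(11d-24).
$$
It vanishes exactly at the points where some line has contact at least four with $X$. By the Monge--Salmon--Cayley theorem, a general point of a smooth surface of degree $d\ge 3$ is not of this kind \cite[\S 11.2]{E-H16}. The zero divisor of the resultant is the \emph{flecnodal divisor}. It contains all the lines of $X$, so these are finite in number.

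\subsection{The Index of a Line}\label{index}

Let $p$ be a point of a line $L\subset X$. Choose affine coordinates centred at $p$ such that $L$ is the $x$-axis and the tangent plane at $p$ is $z=0$. Then
$$
f=\sum_{j\ge 1}f_j(x)y^j,\qquad f_1(0)=0.
$$
The tangent plane at $(x,0,0)$ is $z=f_1(x)y$. So $f_1$ is a local expression of the Gauss map from $L$ to the pencil of planes through $L$, which has degree $d-1$. Setting $\rho_p=\ord_0f_1'$, we get from Hurwitz's formula
\begin{equation}\label{hurwitz}
\sum_{p\in L}\rho_p=2d-4.
\end{equation}
Along $L$ we have $\II=dy\,(f_1'dx+f_2dy)$. Put $q=f_2/f_1'$. Where $f_1'(x)\ne 0$, the second asymptotic line is
$$
\Lambda_x\colon y\mapsto\bigl(x-q(x)y,\ y,\ f_1(x)y\bigr).
$$
Near a point where $q$ is holomorphic, these lines sweep out the graph of $g(x,y)=yf_1(\xi)$, where $\xi=x+yq(\xi)$. By Lagrange's inversion formula, $g=\sum_{j\ge 1}g_j(x)y^j$ with
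\begin{equation}\label{lagrange}
g_1=f_1,\qquad g_{k+1}=\frac1{k!}\frac{d^{k-1}}{dx^{k-1}}\bigl(q^kf_1'\bigr)\quad(k\ge 1).
\end{equation}
The $g_j$ are meromorphic at $0$, and $g_2=f_2$.

\begin{dfn}
The \emph{index} of $L$ is the integer $m\ge 0$ such that $f_j=g_j$ for $j<m+3$ and $f_{m+3}\ne g_{m+3}$.
\end{dfn}

Equivalently, the general $\Lambda_x$ has contact $m+3$ with $X$. In particular $m$ is finite and does not depend on $p$.

The case $m=1$ of the next lemma is in \cite{B-R19}.

\begin{lem}\label{flec}
A line of index $m$ has multiplicity at least $m+1$ in the flecnodal divisor. Consequently
$$
\ell+\sum_Lm(L)\le d(11d-24).
$$
\end{lem}

\begin{proof}
Near a general point of $L$ there are two holomorphic asymptotic vector fields $v_1,v_2$, with $v_1$ tangent to $L$. Up to a unit, the resultant is $\III(v_1)\III(v_2)$. The first factor vanishes on $L$. The second one depends only on the second and third derivatives of $f$, and the same expression for the ruled surface $z=g$ vanishes identically. Since $f\equiv g$ modulo $y^{m+3}$, it is divisible by $y^m$.
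\end{proof}

\subsection{Lines Tangent to a Foliation}

By a foliation we mean a saturated subsheaf $G\subset T$ of rank one. Degrees of sheaves on $X$ are taken with respect to $H$. The following Wronskian argument is standard, see e.g. \cite{FL-P15}.

\begin{lem}\label{wronskian}
At most $3(d-\deg G)$ lines of $X$ are tangent to a foliation $G$. In particular $\deg G\le d$.
\end{lem}

\begin{proof}
Let $v$ be a local generator of $G$ and let $\lambda_0,\lambda_1,\lambda_2$ be general linear forms. The determinants $\det(v^j\lambda_i)_{0\le i,j\le 2}$ define a section of $\mathcal O_X(3)\otimes G^{-3}$. It is non-zero because the general leaf is not a line, and it vanishes on every line tangent to $G$.
\end{proof}

\subsection{The Bogomolov Inequality for Higgs Bundles}

Let $Z$ be a smooth projective surface and $B\subset Z$ a simple normal crossing divisor. A logarithmic Higgs bundle is a vector bundle $E$ with an $\mathcal O_Z$-linear action of $T_Z(-\log B)$ by commuting endomorphisms. Stability is tested on the subsheaves preserved by this action. For $E$ of rank $r$, we set
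$$
\delta(E)=2\ch_2(E)-c_1(E)^2/r.
$$

\begin{thm}[{\cite[Chapter 6]{Mochizuki06}}]\label{BG}
If a logarithmic Higgs bundle $E$ is slope stable with respect to an ample line bundle, then $\delta(E)\le 0$.
\end{thm}

\begin{lem}\label{nef}
The same conclusion holds if $E$ is slope semistable with respect to a nef and big line bundle $P$.
\end{lem}

\begin{proof}
Let $A$ be ample and $P_\varepsilon=P+\varepsilon A$, with $\varepsilon>0$ rational. Refine the Harder--Narasimhan filtration of the Higgs bundle $E$ with respect to $P_\varepsilon$ so that its quotients $E_i$ are torsion-free and stable. Let $r_i$ be their ranks and $\xi_i=c_1(E_i)/r_i-c_1(E)/r$. We have $\delta(E_i)\le\delta(E_i^{**})\le 0$, so the Hodge index theorem gives
$$
\delta(E)\le\sum r_i\xi_i^2\le\sum r_i(\xi_i\cdot P_\varepsilon)^2/P_\varepsilon^2.
$$
Since $E$ is $P$-semistable and the $A$-slopes of its subsheaves are bounded above, $\xi_i\cdot P_\varepsilon\le C\varepsilon$ with $C$ independent of $\varepsilon$. As $\sum r_i\xi_i=0$, the right-hand side tends to zero with $\varepsilon$.
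\end{proof}

\section{Proof of Theorem 1}

Fix a line $L$ of index $m$ and keep the notation of \S\ref{index}. For $p\in L$, let $t_p\ge 0$ be the order of the pole of $q$ at $p$, let $w_p$ be the number of other lines of $X$ through $p$, and set
$$
o_p=\ord_0(f_{m+3}-g_{m+3})\in\mathbb Z.
$$
The directions of the $\Lambda_x$ extend to a line subbundle $A\subset T|_L$, generated near $p$ by $x^{t_p}(\partial_y-q\,\partial_x)$. This defines a line $\Lambda_p$ for every $p\in L$. The projection from $A$ to the normal bundle of $L$ vanishes to order $t_p$ at $p$, so that $\deg A=2-d-\sum t_p$.

The term of order $m+3$ of the equation of $X$ along these lines is a non-zero section of $A^{-(m+3)}\otimes\mathcal O_L(d)$. Up to a unit, its local expression is $x^{(m+3)t_p}(f_{m+3}-g_{m+3})$. Counting its zeros, we find
\begin{equation}\label{zeros}
\sum_{p\in L}o_p=(m+3)(d-2)+d.
\end{equation}
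Observe also that
\begin{equation}\label{regular}
\text{if $t_p=0$ then $o_p\ge 0$, and $o_p\ge 1$ when moreover $\Lambda_p\subset X$.}
\end{equation}

Let us call $p$ \emph{special for $L$} if $t_p=1$, $\rho_p=m+1$ and $w_p\ge 1$.

\begin{lem}\label{local}
If $p$ is not special for $L$, then
\begin{equation}\label{localbound}
w_p-o_p\le\frac{m+2}{m+1}\,\rho_p.
\end{equation}
If $p$ is special for $L$, then $m$ is odd, $w_p=1$, and the left-hand side of \eqref{localbound} exceeds the right-hand side by $1$. In this case the invariants at $p$ of the other line $L'$ through $p$ satisfy
$$
t'_p=0,\qquad\rho'_p\ge 1,\qquad w'_p-o'_p\le 0.
$$
\end{lem}

\begin{proof}
We drop the subscript $p$. The lines of $X$ through $p$ lie in the plane $z=0$, so they give distinct linear factors of $f$. As $f$ contains the monomial $x^{\rho+1}y$, we have $w\le\rho+1$. Hence \eqref{localbound} holds whenever $o\ge 0$ and $\rho\ge m+1$.

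Suppose $t=0$. By \eqref{regular} it remains to treat $\rho\le m$. Here $g$ is holomorphic at the origin, and its lowest homogeneous part is a non-zero multiple of $y(x+q(0)y)^{\rho+1}$. This has degree less than $m+3$, so it is also the lowest homogeneous part of $f$. The only possible line other than $L$ is therefore $\Lambda_p$, and \eqref{regular} gives $w\le o$.

Suppose now $t\ge 1$. By \eqref{lagrange}, $g_{k+1}$ is holomorphic if $\rho\ge kt$, and otherwise it has a pole of order $kt-\rho+k-1$. Since $g_{m+2}=f_{m+2}$ is holomorphic, $\rho\ge(m+1)t$. If $\rho\ge(m+2)t$, then $o\ge 0$ and we are done. So we may assume
\begin{equation}\label{pole}
(m+1)t\le\rho<(m+2)t,\qquad -o=(m+2)t-\rho+m+1.
\end{equation}
Give $x$ weight $1$ and $y$ weight $t+1$, and let $h=\lfloor(\rho+1)/(t+1)\rfloor$, so that $1\le h\le m+1$. By \eqref{lagrange}, for $0\le k\le m+1$ the term $f_{k+1}y^{k+1}$ has weighted order at least $\rho+t+2$, with equality exactly when $k\le h$. The remaining terms of $f$ have weighted order at least $(m+3)(t+1)>\rho+t+2$. Thus the weighted initial form of $f$ is
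$$
\sum_{k=0}^hc_k\,x^{\rho+1-k(t+1)}y^{k+1},\qquad\text{with all }c_k\ne 0.
$$
The equation of a line other than $L$ has initial form $x$, whence
\begin{equation}\label{wbound}
w\le\rho+1-h(t+1)\le\min\{t,\rho-t\}.
\end{equation}
If $m=0$, then \eqref{pole} and \eqref{wbound} give $w-o\le t+1\le 2\rho$. If $m\ge 1$ and $t\ge 2$, they give
$$
w-o\le 2t+m+1\le(m+2)t\le\frac{m+2}{m+1}\,\rho.
$$
Finally let $t=1$, with $m$ arbitrary. Then $\rho=m+1$ and $-o=m+2$, which is the right-hand side of \eqref{localbound}. By \eqref{wbound}, $w=0$ if $m$ is even and $w\le 1$ if $m$ is odd. This proves the first two assertions.

Let $p$ be special. After a substitution $x\mapsto x+cy$, which does not change the initial form, we may assume that $L'$ is the $y$-axis. The series $f$ has weighted order $2h+3$ and contains $xy^{h+1}$. So the coefficient of $x$ in $f$ has order exactly $h+1$ in $y$, and the coefficient of $x^2$ has order at least $h+1$. Therefore $\rho'=h\ge 1$, and the function $q$ of the line $L'$ is holomorphic and vanishes at $p$. This means that $t'=0$ and $\Lambda'_p=L$. By \eqref{regular}, $o'\ge 1=w'$.
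\end{proof}

Let $a(L)$ be the number of points which are special for $L$, and $b(L)$ the number of points of $L$ which are special for another line. A special point lies on exactly two lines, so $\sum a(L)=\sum b(L)$. The bounds on $a(L)$ and $b(L)$ follow from Lemma \ref{local} and \eqref{hurwitz}. A point counted by $b(L)$ is not special for $L$, and there \eqref{localbound} holds with at least $1$ to spare. Summing over $p\in L$ and using \eqref{hurwitz} and \eqref{zeros}, we get
$$
v(L)\le(m+3)(d-2)+d+\frac{m+2}{m+1}(2d-4)+a(L)-b(L),
$$
which is the inequality of Theorem \ref{valency}.\qed

\section{Proof of Theorem 2}

From now on $d\ge 5$, and $L_1,\dots,L_\ell$ are the lines of $X$. We shall deduce the theorem from the following inequality.

\begin{prop}\label{ineq}
Let $0<\alpha\le 4/5$ and $\alpha/2\le\alpha_i\le\alpha$, $i=1,\dots,\ell$, be rational numbers such that $s=\sum\alpha_i\ge\frac92d(d-1)$. Then
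$$
\frac83(d-1)\sum\alpha_i-(d-2)\sum\alpha_i^2-\frac16\Bigl(\sum\alpha_iL_i\Bigr)^2\le\frac{20}3\,d(d-1)^2.
$$
\end{prop}

\subsection{Choice of the Higgs Bundle}

Let $Y\to X$ be the blow-up of all the points lying on at least two lines, with exceptional curves $E_p$. The total transform of $\bigcup L_i$ has simple normal crossing support $B_Y$. Call a point \emph{large} if it lies on at least four lines. Omitting pull-backs from the notation, we put
$$
F=\sum_{p\text{ large}}E_p,\qquad A_i=L_i-\sum_{p\in L_i\text{ large}}E_p.
$$
These are effective divisors on $Y$.

Let $N$ be a common denominator of $\alpha$ and the $\alpha_i$. Take a finite open cover of $Y$ on which the components of $B_Y$ are principal, and adjoin to $\mathbb C(Y)$ the $N$-th roots of their local equations. Normalizing and taking an equivariant log resolution, we obtain a generically finite Galois morphism $Z\to Y$. The reduced preimage $B$ of $B_Y$ has simple normal crossings, and $\alpha F$ and the $\alpha_iA_i$ are Cartier divisors on $Z$. We divide all intersection numbers on $Z$ by the degree of this morphism.

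Let $N_i=\mathcal O_{L_i}(L_i)$ be the normal bundle of $L_i$. The quotients $S^2T\to N_i^2$ induce on $Z$ a map
$$
S^2T\longrightarrow\bigoplus_iN_i^2|_{\alpha_iA_i}.
$$
At most three of the $A_i$ pass through a given point, and the squares of three pairwise independent linear forms in two variables are linearly independent. So the map is surjective and its kernel $\mathcal S$ is locally free. We define
$$
E=\mathcal O_Z\oplus T\oplus\mathcal S(-\alpha F)\ \subset\ W=\mathcal O_Z\oplus T\oplus S^2T.
$$

Vector fields act on $W$ by multiplication in the symmetric algebra of $T$, truncated in degree two. Let $v$ be the image in $T$ of a local section of $T_Y(-\log B_Y)$. Then $v$ vanishes along $F$, and $d\eta_i(v)$ is divisible by $\eta_i$ on $Y$, where $\eta_i$ is a local equation of $L_i$ on $X$. Near $A_i$ the divisor of $\eta_i$ is $A_i+F\ge\alpha_iA_i+\alpha F$. Hence $v\cdot T\subset\mathcal S(-\alpha F)$. Since $T_Z(-\log B)$ maps to the pull-back of $T_Y(-\log B_Y)$, the bundle $E$ is a logarithmic Higgs bundle on $(Z,B)$.

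\subsection{Chern Classes Computations}

We have $c_1(W)=-4K$ and $2\ch_2(W)=6K^2-10c_2(X)$, so that
$$
\delta(W)=-\frac{10}3\bigl(3c_2(X)-K^2\bigr)=-\frac{20}3\,d(d-1)^2.
$$
The Chern character of $N_i^2|_{\alpha_iA_i}$ is $e^{2L_i}(1-e^{-\alpha_iA_i})$. If $h_i$ is the number of large points on $L_i$, then $L_i\cdot A_i=2-d$, $A_i^2=2-d-h_i$ and $A_i\cdot F=h_i$. Therefore
$$
2\ch_2(E)=2\ch_2(W)+(d-2)\sum_i(4\alpha_i-\alpha_i^2)+\sum_{p\text{ large}}\Bigl(\sum_{L_i\ni p}\alpha_i(2\alpha-\alpha_i)-3\alpha^2\Bigr).
$$
The last sum is non-negative, because $\alpha_i(2\alpha-\alpha_i)\ge 3\alpha^2/4$. Moreover $c_1(E)$ differs from $-4K-\sum\alpha_iL_i$ by a combination of the $E_p$, so $c_1(E)^2\le(4K+\sum\alpha_iL_i)^2$. As $4(d-2)-\frac43(d-4)=\frac83(d-1)$, we conclude that
$$
\delta(E)\ge-\frac{20}3d(d-1)^2+\frac83(d-1)\sum\alpha_i-(d-2)\sum\alpha_i^2-\frac16\Bigl(\sum\alpha_iL_i\Bigr)^2.
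$$
By Lemma \ref{nef}, Proposition \ref{ineq} is now a consequence of the next lemma.

\subsection{Semistability}

\begin{lem}
The Higgs bundle $E$ is semistable with respect to $H$.
\end{lem}

\begin{proof}
Put $\kappa=K\cdot H=d(d-4)$. The slope of $E$ is $\mu=-(4\kappa+s)/6$, and by hypothesis and Lemma \ref{flec}
\begin{equation}\label{range}
\tfrac92d(d-1)\le s\le d(11d-24).
\end{equation}
Suppose that $E$ is not semistable. Its maximal destabilizing Higgs subsheaf is unique. So it is invariant under the Galois group, and also under the $\mathbb C^*$-action given by the grading, which only rescales the Higgs field. It thus agrees generically with the pull-back of a saturated subsheaf
$$
U_0\oplus U_1\oplus U_2\subset\mathcal O_X\oplus T\oplus S^2T,\qquad T\cdot U_0\subset U_1,\quad T\cdot U_1\subset U_2.
$$
As it is proper and non-zero, $U_0=0$ and $U_2\ne 0$.

Let $\ell'$ be the number of indices $i$ for which $U_2\to N_i^2$ is zero, and let $s'$ be the sum of the $\alpha_i$ over the other indices. The degree of the destabilizing subsheaf is
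$$
u=\deg U_1+\deg U_2-s'.
$$
Since $s'\ge 0$, for every $0\le\theta\le 1$ we have
\begin{equation}\label{theta}
s'\ge\theta\bigl(s-\tfrac45\ell'\bigr)\ge\theta(s-\ell').
\end{equation}
We show in each case that the slope is less than $\mu$, which is a contradiction. All the final comparisons follow from \eqref{range}.

\emph{Rank of $U_2$ equal to three.} Here $u=\deg U_1-3\kappa-s$. If $U_1=0$ the slope is $-\kappa-s/3<\mu$, and if $U_1=T$ it is $-(4\kappa+s)/5<\mu$. If $U_1$ is a foliation, Lemma \ref{wronskian} gives $u\le d-3\kappa-s<4\mu$.

\emph{Rank of $U_2$ equal to two.} The annihilator of $U_2$ is a saturated line bundle $Q^{-1}\subset S^2T^*$, and $\deg U_2=-3\kappa-\deg Q$. Its discriminant is a section of $Q^2\otimes\mathcal O_X(2K)$, which vanishes on the $\ell'$ lines. If it is not identically zero, then $U_1=0$ and $\ell'\le 2\kappa+2\deg Q$. Taking $\theta=1/2$ in \eqref{theta}, we get $u\le-2\kappa-s/2<2\mu$.

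Otherwise $U_2=G\cdot T$ for a foliation $G$, so $\deg U_2=2\deg G-\kappa$, and $\ell'\le 3(d-\deg G)$ by Lemma \ref{wronskian}. If $U_1=0$, then $\theta=2/3$ gives $u\le 2d-\kappa-2s/3$, which is less than $2\mu$ because $s>\kappa+6d$. If $U_1=G$, then $\theta=1$ gives $u\le 3d-\kappa-s$, which is less than $3\mu$ because $s>2\kappa+6d$.

\emph{Rank of $U_2$ equal to one.} Here $U_1=0$. Since $T^*\simeq T\otimes\mathcal O_X(K)$, the form $\II$ defines a saturated line bundle $P=\mathcal O_X(-dH-2K)\subset S^2T$, whose linear factors are the asymptotic directions. If $U_2=P$, then $u\le-d^2-2\kappa$, which is less than $\mu$ because $s<6d^2+8\kappa$.

If $U_2$ and $P$ generically have no common factor, their resultant is a non-zero section of $U_2^{-2}\otimes\mathcal O_X(2d)$ vanishing on the $\ell'$ lines. So $\ell'\le 2d^2-2\deg U_2$. The first inequality of \eqref{theta}, with $\theta=5/8$, gives $u\le d^2-5s/8$. This is less than $\mu$ because $11s/24>d^2+2\kappa/3$.

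If they have exactly one common factor, then this factor is defined over $\mathbb C(X)$, so $U_2=G_1\cdot G_2$ for two foliations. Lemma \ref{wronskian} gives $\ell'\le 6d-3\deg U_2$, and $\theta=1/3$ gives $u\le 2d-s/3$. This is less than $\mu$ because $s>4\kappa+12d=4d(d-1)$.
\end{proof}

\subsection{End of the Proof of Theorem 2}

Put $\ell_0=\frac58d(13d-24)$. Both bounds in the theorem are at least $\ell_0$, so we may assume $\ell\ge\ell_0$. Let $m_i=m(L_i)$ and $M=\sum m_i$. By Lemma \ref{flec},
\begin{equation}\label{budget}
M\le d(11d-24)-\ell\le 3d(d-2).
\end{equation}
Set
$$
e_i=\frac{v(L_i)-(8d-14)}{d-2},\qquad c_i=\frac{a(L_i)-b(L_i)}{d-2}.
$$
By Theorem \ref{valency} we have $\sum c_i=0$ and
\begin{equation}\label{excess}
e_i\le\frac{m_i(m_i-1)}{m_i+1}+c_i,\qquad -2\le c_i\le\frac2{m_i+1},
\end{equation}
with $c_i\le 0$ if $m_i$ is even.

Let $\varepsilon_i$ be the point of $[0,3]$ closest to $e_i$. By \eqref{excess}, for $m_i=0,1,2,3,4$ we have respectively
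\begin{equation}\label{eps}
\varepsilon_i\le 0,\ 1,\ \tfrac23,\ 2,\ \tfrac{12}5.
\end{equation}
In particular $\varepsilon_i\le m_i$ for all $i$, so $\sum\varepsilon_i\le 3d(d-2)$. We choose the weights
$$
\alpha=\frac{8(d-1)}{13d-24}\le\frac45,\qquad\alpha_i=\alpha\Bigl(1-\frac{\varepsilon_i}6\Bigr).
$$
Their sum is at least $\alpha\bigl(\ell_0-\frac12d(d-2)\bigr)\ge\frac9{10}\alpha\ell_0=\frac92d(d-1)$, so Proposition \ref{ineq} applies. We expand its inequality by means of
$$
L_i\cdot\sum_jL_j=7d-12+(d-2)e_i
$$
and multiply by $36/\alpha^2$. By the choice of $\alpha$, the multiples of $\sum\varepsilon_i$ cancel, and we are left with
\begin{equation}\label{expanded}
6(13d-24)(\ell-\ell_0)\le(d-2)\sum\psi_i+\frac16\Bigl(\sum\varepsilon_iL_i\Bigr)^2,
\end{equation}
where $\psi_i=6e_i-2\varepsilon_ie_i+\varepsilon_i^2$. By the Hodge index theorem, the last term is at most
$$
\frac1{6d}\Bigl(\sum\varepsilon_i\Bigr)^2\le\frac{d-2}2\sum\varepsilon_i.
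$$

We claim that
\begin{equation}\label{claim}
\psi_i+\frac{\varepsilon_i}2\le\frac{11}4\,m_i+3c_i.
\end{equation}
Indeed, $\psi_i$ is the minimum of $6e_i-2\varepsilon e_i+\varepsilon^2$ for $0\le\varepsilon\le 3$, so we may bound it with any such $\varepsilon$, and then use \eqref{excess} and \eqref{eps}.
\begin{itemize}
\item If $m_i=0$, then $\varepsilon_i=0$ and $\psi_i\le 6c_i\le 3c_i$.
\item If $m_i=1$, then $\varepsilon=1$ gives $\psi_i\le 4c_i+1\le 3c_i+2$, and $\varepsilon_i\le 1$.
\item If $m_i=2,3,4,5$, then $\varepsilon=3/2$ gives $\psi_i\le 3e_i+9/4$. So $\psi_i+\varepsilon_i/2-3c_i$ is at most $\frac{55}{12}$, $\frac{31}4$, $\frac{213}{20}$, $\frac{55}4$ respectively.
\item If $m_i\ge 6$, then $\varepsilon=3$ gives $\psi_i\le 9$, so $\psi_i+\varepsilon_i/2-3c_i\le\frac{33}2$.
\end{itemize}
This proves the claim.

Summing \eqref{claim} over $i$ and inserting the result in \eqref{expanded}, we obtain
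$$
\ell-\ell_0\le\frac{11(d-2)}{24(13d-24)}\,M\le\frac{11}{312}\,M\le\frac M{28}.
$$
Together with \eqref{budget} this gives $29\,\ell\le 28\,\ell_0+d(11d-24)$, that is,
$$
\ell\le\frac{d(477d-888)}{58}.
$$
If all indices are at most one, then $\sum e_i\le 0$ by \eqref{excess}. In this case we take all $\varepsilon_i=0$ instead, and \eqref{expanded} gives $\ell\le\ell_0$.\qed

\begin{rem}
The coefficient $65/8$ is the limit of this argument. Even with equal weights and $v(L)=8d-14$ for every line, Proposition \ref{ineq} gives exactly $\ell_0$. To reach $7d^2$ in this way, one would need the average of $v(L)$ to be at most about $6.2\,d$.
\end{rem}

\end{document}
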